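\documentclass[reqno]{amsart}
\usepackage{amsthm, amsmath, amsfonts, amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ta}{\theta}
\newcommand{\ld}{\lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\nms}[1]{\| #1 \|}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\keywords{$l^2$ decoupling, parabola, high-low method}
\subjclass[2020]{Primary 42B15; Secondary 11L07}

\title{The sharp $l^2$ decoupling constant for the parabola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
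\begin{abstract}
We show that the $l^2$ decoupling constant for the real parabola at the critical exponent $p = 6$ is comparable to $(\log\frac{1}{\delta})^{1/6}$.
This matches Bourgain's lower bound. The best previous upper bound was $O(\log\frac{1}{\delta})$.
The proof splits the input according to the level set being estimated, and derives a recursion that passes from scale $\delta$
to an arbitrarily small power of $\delta$ at the cost of a fixed multiplicative constant.
\end{abstract}

\maketitle

\section{Introduction}
Write $e(a) := e^{2\pi i a}$. The extension operator for the arc of the parabola above an interval $J \subset [0, 1]$ is
\[
(\E_{J}g)(x) := \int_{J}g(\xi)e(\xi x_1 + \xi^2 x_2)\, d\xi, \qquad g \in L^{1}([0, 1]).
\]
We use $P_{\ell}(I)$ for the partition of $I$ into intervals of length $\ell$. To a square $B$ with center $c_B$ and side length $R$ we attach
the weight $w_{B}(x) := (1 + |x - c_B|/R)^{-100}$. When $\delta^{-1} \in \N$, the decoupling constant $D(\delta)$ is the least number for which
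\[
\nms{\E_{[0, 1]}g}_{L^{6}(B)} \leq D(\delta)\Big(\sum_{J \in P_{\delta}([0, 1])}\nms{\E_{J}g}_{L^{6}(w_B)}^{2}\Big)^{1/2}
\]
holds for every $g$ and every square $B$ of side length $\delta^{-2}$.

Bourgain and Demeter \cite{bd} proved that $D(\delta) \lsm_{\vep} \delta^{-\vep}$. Li \cite{li} used ideas from efficient congruencing to obtain
$D(\delta) \leq \exp(30\log\frac{1}{\delta}/\log\log\frac{1}{\delta})$ for small $\delta$. The high-low method of Guth, Maldague, and Wang \cite{gmw}
gave $D(\delta) \lsm (\log\frac{1}{\delta})^{C}$ for a large $C$, and Du \cite{du} recently reached $C = 1$. In the other direction,
an example of Bourgain \cite{bourgain} shows that $C$ cannot be less than $1/6$. We close this gap.

\begin{thm}\label{main}
For all $\delta$ with $\delta^{-1} \in \N$,
\[
D(\delta) \sim \Big(\log\frac{2}{\delta}\Big)^{1/6}.
\]
\end{thm}

The upper bound follows from a global statement. For an interval $I$ with left endpoint $c_I$, let
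\[
\mc{N}_{a}(I) := \{\xi \in \R^2 : |\xi_1 - c_I| \leq a|I|,\ |\xi_2 - \xi_1^2| \leq a|I|^2\}.
\]

\begin{thm}\label{global}
Let $\delta^{-1} \in \N$, and for each $J \in P_{\delta}([0, 1])$ let $f_J \in L^{6}(\R^2)$ have Fourier support in $\mc{N}_{2}(J)$. Then
\[
\Big\|\sum_{J}f_J\Big\|_{6} \lsm \Big(\log\frac{2}{\delta}\Big)^{1/6}\Big(\sum_{J}\nms{f_J}_{6}^{2}\Big)^{1/2}.
\]
\end{thm}

Theorem \ref{main} contains the discrete restriction estimate
\[
\Big\|\sum_{j = 1}^{N}a_j e(jx + j^2 t)\Big\|_{L^{6}(\mathbb{T}^2)} \lsm (\log 2N)^{1/6}\Big(\sum_{j}|a_j|^2\Big)^{1/2}.
\]
This special case is known. After Guo, Li, and Yung \cite{gly} obtained the exponent $2 + \vep$, it was proved by
Deng, Fan, Guo, Guo, and Luo \cite{dfggl} and independently by Li and Yung \cite{ly}.
Those arguments are $p$-adic and do not bound $D(\delta)$.

\subsection{Notation and weight functions}
Implicit constants, and constants called $C$ or $c$, are absolute unless stated otherwise. The interval $aI$ is the concentric dilate of $I$.
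For a square $Q$ of side length $\ell$, put $\av{F}_{Q} := |Q|^{-1}\int Fw_Q$. We have $\av{1}_Q \leq 1$, and $\av{F}_Q \lsm \inf_{Q}\mc{M}F$ for $F \geq 0$,
where $\mc{M}$ is the Hardy--Littlewood maximal operator. Also $\sum_{Q}w_Q \lsm 1$ for any tiling of $\R^2$ by congruent squares.
If $\wh{F}$ is supported in a disc of radius $O(1/\ell)$, Bernstein's inequality gives $\sup_{Q}|F|^2 \lsm \av{|F|^2}_Q$.

Fix a Schwartz function $\eta \geq 1_{[-1/2, 1/2]^2}$ with $\wh{\eta}$ supported in $\{|\xi| \leq 1/100\}$, and let $\eta_Q(x) := \eta((x - c_Q)/\ell)$.
Fix a smooth $0 \leq \chi \leq 1$ that equals $1$ on $15[0, 1]$ and is supported in $20[0, 1]$, and let $\chi_J(t) := \chi((t - c_J)/|J|)$.
We will twice use the following consequence of the layer cake formula:
\begin{equation}\label{layer}
\int_{\{|F| > \mu\}}|F|^{p} \lsm_{p} \mu^{p}\int_{1/2}^{\infty}s^{p - 1}|\{|F| > s\mu\}|\, ds.
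\end{equation}

\subsection{Outline of the proof of Theorem \ref{main}}\label{outline}
We will decompose the input differently at each level, so we need a stronger constant than $D(\delta)$.
Let $\delta = 2^{-n}$ with $n \geq 0$. The letter $\ta$ always denotes an element of $P_{\delta}([0, 1])$. For an interval $I$, set
\[
\Psi_I(\xi) := \Big(\frac{\xi_1 - c_I}{|I|}, \frac{\xi_2 - 2c_I\xi_1 + c_I^2}{|I|^2}\Big).
\]
Fix a Schwartz function $\phi$ such that $\wh{\phi}$ equals $1$ near $\mc{N}_3([0, 1])$ and is supported in $\mc{N}_{4}([0, 1])$.
Define $\phi_\ta$ by $\wh{\phi_\ta} = \wh{\phi} \circ \Psi_\ta$. Then $\wh{\phi_\ta}$ is supported in $\mc{N}_4(\ta)$ and
\begin{equation}\label{kernel}
|\phi_\ta(x)| = \delta^{3}|\phi(\delta(x_1 + 2c_\ta x_2), \delta^2 x_2)|.
\end{equation}
For a family of functions $u = (u_\ta)$, write $T_J u := \sum_{\ta \subset J}\phi_\ta \ast u_\ta$ and $T := T_{[0, 1]}$.

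An \emph{amplitude} is a family $v = (v_\ta)$ of nonnegative functions in $L^2 \cap L^\infty$. We write $|u| \leq v$ if $|u_\ta| \leq v_\ta$ for all $\ta$,
and we obtain $v|_J$ from $v$ by setting $v_\ta = 0$ for $\ta \not\subset J$. Define
\[
\nms{v} := \Big(\sum_{\ta}\nms{v_\ta}_{6}^{2}\Big)^{1/2}, \qquad \ld_{v}(\alpha) := \sup_{|u| \leq v}|\{|Tu| > \alpha\}|.
\]
Let $M(n)$ be the least constant such that, for every amplitude $v$,
\begin{equation}\label{mdef}
\int_{0}^{\infty}\alpha^{5}\ld_{v}(\alpha)\, d\alpha \leq M(n)\nms{v}^{6}.
\end{equation}
The supremum is inside the integral, so $u$ may depend on $\alpha$. Our goal is $M(n) \lsm n + 1$.

An amplitude $v \neq 0$ determines weights $W_J := \nms{v|_J}^{2}/\nms{v}^2$, which are additive in $J$ and have total mass $1$.
Intervals of weight zero contribute nothing and are omitted from all sums. For $0 \leq k \leq n$ and $\beta > 0$, the \emph{large part} of $v$ is the amplitude
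\[
v^{\beta, k}_{\ta} := v_\ta 1_{\{v_\ta^2 > \beta^2 W_\sigma W_\ta\}}, \qquad \text{where } \ta \subset \sigma \in P_{2^{-k}}([0, 1]).
\]
Call dyadic intervals $J, J' \subset [0, 1]$ of length at least $\delta$ \emph{separated} if $\dist(J, J') \geq 100\max(|J|, |J'|)$, and put
\[
E_{J, J'}(u, \alpha) := \{|T_J u| > \alpha\} \cap \{|T_{J'}u| > \alpha\}.
\]
The argument rests on four lemmas, all proved in Section \ref{pf}.

\begin{lemma}[Parabolic rescaling]\label{parab}
$M(n)$ is finite and nondecreasing in $n$. If $0 \leq k \leq n$ and $\sigma \in P_{2^{-k}}([0, 1])$, then
$\int_{0}^{\infty}\alpha^5\ld_{v|_\sigma}(\alpha)\, d\alpha \leq M(n - k)\nms{v|_\sigma}^6$.
\end{lemma}

\begin{lemma}[Bilinear reduction]\label{bilred}
For each $\vep > 0$ there is $K = K(\vep) \geq 1$ with the following property. Given $n$ and $v$ with $\nms{v} = 1$, there are a set $\mc{Q}$ of at most $K$ separated pairs
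and a nonincreasing function $R \geq 0$ such that $\int_0^\infty \alpha^5 R(\alpha)\, d\alpha \leq \vep M(n) + K$ and
\[
|\{|Tu| > \alpha\}| \leq R(\alpha) + \sum_{(J, J') \in \mc{Q}}|E_{J, J'}(u, \alpha/K)|
\]
for all $|u| \leq v$ and all $\alpha > 0$.
\end{lemma}

\begin{lemma}[Small amplitudes]\label{small}
Let $\nms{v} = 1$, $0 \leq k \leq n$, $\beta > 0$, and $|u| \leq v' \leq v$. Suppose that $|u_\ta|^2 \leq \beta^2 W_\sigma W_\ta$ whenever
$\ta \subset \sigma \in P_{2^{-k}}([0, 1])$, the weights being those of $v$. There is an absolute $C$ such that for all separated $J, J'$,
\[
|E_{J, J'}(u, C\beta)| \lsm \sum_{\sigma \in P_{2^{-k}}([0, 1])}W_\sigma^4\int_{1/2}^{\infty}s^{4}\ld_{v'|_\sigma}(s\beta W_\sigma)\, ds.
\]
\end{lemma}

\begin{lemma}[Large amplitudes]\label{large}
Let $n \geq 2$ be even, $\nms{v} = 1$, and $\kappa > 0$. For all separated $J, J'$,
\[
\int_{0}^{\infty}\alpha^{5}\sup_{|u| \leq v^{\kappa\alpha, n/2}}|E_{J, J'}(u, \alpha)|\, d\alpha \lsm (1 + \kappa^{-2})n.
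\]
\end{lemma}

Lemma \ref{small} says that the small part decouples to scale $2^{-k}$ with a loss independent of $k$. Lemma \ref{large} is the source of the logarithm.
It requires $k \leq n/2$, because the tubes dual to caps of length $2^{-k}$ must fit inside the squares of side $\delta^{-1}$ on which the square function is essentially constant.

Using the four lemmas at $k = n/2$ gives $M(n) \leq Cn + C_0 M(n/2)$, which yields only some power of $n$. Instead, we use them to extend Lemma \ref{large} to $k = (1 - 2^{-i})n$,
with a constant depending on $i$. A single application of Lemma \ref{small} at that scale then gives the following.

\begin{lemma}\label{rec}
There is an absolute constant $C_0$, and for each $i \geq 1$ a constant $C_i$, such that
\[
M(n) \leq C_i n + C_0 M(2^{-i}n)
\]
whenever $n$ is a positive multiple of $2^i$.
\end{lemma}

Since $C_0$ does not depend on $i$, we may take $2^i \geq 2C_0$, and $M(n) \lsm n + 1$ follows.

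\subsection{Comparison with \cite{dfggl, du, ly}}
The closest earlier result is Du's weak-type inequality \cite[Theorem 1.2]{du},
\begin{equation}\label{duweak}
\alpha^6\Big|\Big\{\Big|\sum_J f_J\Big| > \alpha\Big\}\Big| \lsm \Big(\sum_J \nms{f_J}_{\infty}^2\Big)^2\sum_J\nms{f_J}_2^2.
\end{equation}
A strong-type version over $\mathbb{Q}_p$, with one logarithm and the same right hand side, is the main theorem of \cite{ly}.
This right hand side dominates $(\sum_J\nms{f_J}_6^2)^3$, and is much larger when the $f_J$ take many different sizes.
Separating these sizes and adding up the resulting estimates costs a further $(\log\frac{1}{\delta})^{5/6}$.
The new point in Theorem \ref{global} is that this second loss does not occur. We do not use \eqref{duweak}, and we do not prune wave packets scale by scale.

Several of our tools come from earlier work. Separating a square function into high and low frequencies and combining this with local bilinear restriction is the method of \cite{gmw}.
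Stopping when a square function first crosses one fixed threshold, as in Lemma \ref{stop}, is done in \cite{du, ly}.
The threshold defining $v^{\beta, k}$ is a weighted relative of the one in the amplitude dependent wave envelope estimates of Guth and Maldague \cite{gm}.
Lemma \ref{bilred} uses the broad-narrow dichotomy of Bourgain and Guth \cite{bg}; Littlewood--Paley theory also enters the bilinear reduction of \cite{dfggl}.
The proof of Lemma \ref{sector} is Bourgain's Calder\'on--Zygmund argument for $K$-closedness \cite{kclosed}.

\subsection{Overview}
Section \ref{pf} proves the lemmas above, Theorem \ref{global}, and the upper bound in Theorem \ref{main}. It uses only the Calder\'on--Zygmund decomposition,
the maximal theorem, and the Littlewood--Paley inequality, for which see \cite{stein}. Section \ref{lower} recalls the lower bound.

\section{Proof of the upper bound}\label{pf}

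\subsection{Parabolic rescaling}\label{rescale}
Let $I = [c, c + d]$. The map $\Psi_I$ sends $\xi_1$ to $(\xi_1 - c)/d$ and divides $\xi_2 - \xi_1^2$ by $d^2$.
If $\ta'$ is the image of an interval $\ta$, then $\Psi_I$ therefore maps $\mc{N}_a(\ta)$ to $\mc{N}_a(\ta')$, and $\Psi_\ta = \Psi_{\ta'} \circ \Psi_I$.
In physical space this amounts to writing
\[
F(x) = e(cx_1 + c^2x_2)\widetilde{F}(d(x_1 + 2cx_2), d^2x_2).
\]
This substitution turns $\phi_\ta \ast u_\ta$ into $\phi_{\ta'} \ast \widetilde{u}_\ta$, preserves moduli, and multiplies Lebesgue measure by a constant.

\begin{proof}[Proof of Lemma \ref{parab}]
If $|u| \leq v$, then $|Tu| \leq \sum_\ta |\phi_\ta| \ast v_\ta$, and hence $M(n) \lsm 2^{3n}$. Rescaling with $I = \sigma$ identifies the amplitudes at scale $2^{-n}$ that are supported
in $\sigma$ with all amplitudes at scale $2^{-(n - k)}$. It multiplies the two sides of \eqref{mdef} by the same factor.
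This gives the stated inequality and also $M(n - k) \leq M(n)$.
\end{proof}

We also use rescaling to normalize a separated pair.

\begin{defn}
A \emph{transverse configuration at scale $\rho \leq 1/10$} consists of intervals $I_1, I_2 \subset [-2, 2]$ at distance at least $1/2$, each partitioned into intervals $\sigma$ of length $\rho$,
together with functions $F_\sigma \in L^2 \cap L^\infty$ with Fourier support in $\mc{N}_6(\sigma)$. We write $F_\tau := \sum_{\sigma \subset \tau}F_\sigma$ and
$E(\alpha) := \{|F_{I_1}| > \alpha\} \cap \{|F_{I_2}| > \alpha\}$.
A \emph{grouping} is a partition of $I_1$ and $I_2$ into intervals $\tau$ that are unions of $\sigma$'s.
\end{defn}

Given $u$, $k$, and a separated pair $J, J'$ at distance $d$, define
\begin{equation}\label{fdef}
f_\ta := \begin{cases}\phi_\ta \ast u_\ta & \text{if } \ta \subset J \cup J',\\ 0 & \text{otherwise,}\end{cases} \qquad
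f_I := \sum_{\ta \subset I}f_\ta, \qquad S_I := \sum_{\ta \subset I}|f_\ta|^2.
\end{equation}
If $2^{-k} > d/10$, then $J$ lies in a single $\sigma \in P_{2^{-k}}([0, 1])$. We call this the \emph{degenerate case}.
Otherwise, rescale so that the gap between $J$ and $J'$ becomes $[0, 1]$. Each $f_\sigma$ has Fourier support in $\mc{N}_5(\sigma)$.
So the $f_\sigma$ with $\sigma$ overlapping $J$ or $J'$ form a transverse configuration at scale $\rho = 2^{-k}/d$, and $E_{J, J'}(u, \alpha)$ becomes $E(\alpha)$.
Rescaled intervals keep their names and their weights.

\subsection{A Fefferman--C\'ordoba argument}
Consider finitely many nonoverlapping intervals $\sigma$ of a common length $\rho$, and functions $F_\sigma \in L^2 \cap L^\infty$ with Fourier support in $\mc{N}_6(\sigma)$.
If the interval $J$ is a union of such $\sigma$, the \emph{high part} of $|F_J|^2$ (at scale $\rho$) is the real function
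\[
h_J := \sum_{\substack{\sigma, \sigma' \subset J\\ |c_\sigma - c_{\sigma'}| \geq 24\rho}}F_\sigma\ov{F_{\sigma'}}.
\]
The next lemma is classical; see \cite{cordoba, fefferman}.

\begin{lemma}\label{fc}
We have $\big||F_J|^2 - h_J\big| \lsm \sum_{\sigma \subset J}|F_\sigma|^2$, and $\wh{h_J}$ is supported in the sector $\{\omega : \omega_2/(2\omega_1) \in 15J\}$.
For any collection of nonoverlapping $J$,
\[
\Big\|\sum_J h_J\Big\|_2^2 \lsm \sum_J\int\Big(\sum_{\sigma \subset J}|F_\sigma|^2\Big)^2.
\]
\end{lemma}
\begin{proof}
The first claim holds because each $\sigma$ belongs to $O(1)$ of the omitted pairs. Suppose $|c_\sigma - c_{\sigma'}| \geq 24\rho$ and $\omega = \xi - \xi'$,
where $\xi \in \mc{N}_6(\sigma)$ and $\xi' \in \mc{N}_6(\sigma')$. Then $|\omega_1| \geq 12\rho$ and $|\omega_2 - \omega_1(\xi_1 + \xi_1')| \leq 12\rho^2$. Therefore
\[
|\omega_1 - (c_\sigma - c_{\sigma'})| \leq 12\rho, \qquad |\omega_2/\omega_1 - (c_\sigma + c_{\sigma'})| \leq 13\rho.
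\]
The second inequality gives the support claim. Together, the two show that $\omega$ determines $(\sigma, \sigma')$ up to $O(1)$ choices, and Plancherel's theorem finishes the proof.
\end{proof}

We also need a form of this orthogonality that sees only the large values of each $h_J$.

\begin{lemma}\label{sector}
Let $J$ range over a finite family of intervals such that the $20J$ have bounded overlap. Let $h_J \in L^2$ be real, with Fourier support in $\{\omega_2/(2\omega_1) \in 15J\}$.
If $\mu_J > 0$ and $t \geq \sum_J \mu_J$, then for a suitable constant $C$,
\[
\Big|\Big\{\Big|\sum_J h_J\Big| > Ct\Big\}\Big| \lsm t^{-2}\sum_J\int_{\{|h_J| > \mu_J\}}|h_J|^2.
\]
\end{lemma}
\begin{proof}
Let $\Pi_J$ be the Fourier multiplier with symbol $\chi_J(\omega_2/(2\omega_1))$. It is self-adjoint and $\Pi_J h_J = h_J$. We claim that for $b \in L^1 \cap L^2$,
\begin{equation}\label{kcl}
\Big|\int h_J\ov{b}\Big| \lsm \mu_J\nms{b}_1 + \nms{h_J 1_{\{|h_J| > \mu_J\}}}_2\nms{\Pi_J b}_2.
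\end{equation}
A linear change of variables reduces this to $J = [0, 1]$. Then $\Pi = \Pi_J$ is a fixed Calder\'on--Zygmund operator, since its symbol is smooth away from the origin and homogeneous of degree $0$.
We may assume $\Pi b \neq 0$, as otherwise the left hand side vanishes.

Take the Calder\'on--Zygmund decomposition $b = b_0 + b_1$ at height $s := \nms{\Pi b}_2^2/\nms{b}_1$, and let $O$ be the union of the dilated bad cubes. Then
\[
\nms{b_0}_1 \leq \nms{b}_1, \quad \nms{b_0}_2^2 \lsm s\nms{b}_1 = \nms{\Pi b}_2^2, \quad |O| \lsm \nms{b}_1/s, \quad \nms{\Pi b_1}_{L^1(O^c)} \lsm \nms{b}_1.
\]
It follows that $\nms{\Pi b_1}_2 \leq \nms{\Pi b}_2 + \nms{b_0}_2 \lsm \nms{\Pi b}_2$, and so $\nms{\Pi b_1}_{L^1(O)} \lsm |O|^{1/2}\nms{\Pi b}_2 \lsm \nms{b}_1$.
Thus $b' := b_0 + \Pi b_1$ satisfies $\nms{b'}_1 \lsm \nms{b}_1$ and $\nms{b'}_2 \lsm \nms{\Pi b}_2$. Since $\int h_J\ov{b} = \int h_J\ov{b'}$, splitting $h_J$ at height $\mu_J$ proves \eqref{kcl}.

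Now let $Y := \{|\sum_J h_J| > Ct\}$ and $b := 1_Y\operatorname{sgn}\sum_J h_J$. By bounded overlap, $\sum_J\nms{\Pi_J b}_2^2 \lsm |Y|$. Summing \eqref{kcl} in $J$ gives
\[
Ct|Y| \lsm t|Y| + |Y|^{1/2}\Big(\sum_J\int_{\{|h_J| > \mu_J\}}|h_J|^2\Big)^{1/2}.
\]
For large $C$, the first term on the right can be absorbed.
\end{proof}

\subsection{Bilinear reduction}
\begin{proof}[Proof of Lemma \ref{bilred}]
Let $0 < \vep_1, \vep_2 < 1$ be chosen at the end, and write $M = M(n)$. Grouping consecutive $\ta$'s greedily, partition $[0, 1]$ into $O(1/\vep_1)$ intervals $I$,
each of which is either a single $\ta$ or has $W_I \leq \vep_1$. Let $Z$ be the set of their endpoints.

Let $\mc{J}$ be the family of maximal dyadic intervals $J \subset [0, 1]$ with $|J| \geq \delta$ and $\dist(J, Z) \geq 100|J|$. By maximality, $\dist(J, Z) \sim |J|$.
Every point of $20J$ is at distance $\sim |J|$ from $Z$, so the intervals $20J$ have bounded overlap. Each $J \in \mc{J}$ lies in an $I$ with $W_I \leq \vep_1$,
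and two members of $\mc{J}$ that lie in different $I$ are separated. All but $O(1/\vep_1)$ of the $\ta$ are covered by $\mc{J}$.

For $|u| \leq v$, write $Tu = F_0 + F_1 + F_2$. Here $F_0$ is the contribution of the uncovered $\ta$, $F_1$ that of the $J \in \mc{J}$ with $W_J \leq \vep_2$, and $F_2$ that of the remaining $J$.
If $|Tu| > \alpha$, one of the three terms exceeds $\alpha/3$ in modulus.

\emph{The term $F_0$.} Let $V$ be the sum of $|\phi_\ta| \ast v_\ta$ over the uncovered $\ta$. Then $|F_0| \leq V$ and $\nms{V}_6 \lsm \vep_1^{-1/2}$. Put $R_0(\alpha) := |\{V > \alpha/3\}|$.

\emph{The term $F_2$.} At most $1/\vep_2$ intervals $J$ occur in $F_2$. Let $\mc{Q}$ consist of the pairs of such intervals that lie in different $I$, and let $F_{2, I}$ be the part of $F_2$ coming from $I$.
Suppose $|F_2(x)| > \alpha/3$ while $|F_{2, I}(x)| \leq \alpha/6$ for every $I$. The $J$ with $|T_J u(x)| \leq \vep_2\alpha/6$ contribute at most $\alpha/6$ in total, so the other $J$ cannot all lie in one $I$.
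Hence
\[
|\{|F_2| > \alpha/3\}| \leq R_2(\alpha) + \sum_{\mc{Q}}|E_{J, J'}(u, \vep_2\alpha/6)|, \qquad R_2(\alpha) := \sum_{I : W_I \leq \vep_1}\ld_{v|_I}(\alpha/6).
\]
By \eqref{mdef}, $\int\alpha^5R_2\, d\alpha \lsm M\sum_{W_I \leq \vep_1}W_I^3 \leq \vep_1^2 M$.

\emph{The term $F_1$.} For the rest of the proof, $J$ runs over the members of $\mc{J}$ with $W_J \leq \vep_2$. Put $G := \sum_J|T_J u|^2$ and $\nu(t) := \sup_{|u| \leq v}|\{G > t\}|$. We first show that
\begin{equation}\label{sqgain}
\int_0^\infty t^2\nu(t)\, dt \lsm 1 + \vep_2 M.
\end{equation}
Let $h_J$ be the high part of $|T_J u|^2$ at scale $\delta$, and let $\Gamma_J := \sum_{\ta \subset J}(|\phi_\ta| \ast v_\ta)^2$.
Then $\big||T_J u|^2 - h_J\big| \lsm \Gamma_J$ and $\nms{\Gamma_J}_3 \lsm W_J$. So by \eqref{mdef}, the function $\nu_J(t) := \sup_{|u| \leq v}|\{|h_J| > t\}|$ satisfies
$\int t^2\nu_J(t)\, dt \lsm (1 + M)W_J^3$. Lemma \ref{sector} with $\mu_J = tW_J$, followed by \eqref{layer}, gives
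\[
\Big|\Big\{\Big|\sum_J h_J\Big| > Ct\Big\}\Big| \lsm \sum_J W_J^2\int_{1/2}^{\infty}s\,\nu_J(stW_J)\, ds.
\]
The right hand side does not depend on $u$, and its integral against $t^2\, dt$ is $\lsm (1 + M)\sum_J W_J^2 \leq \vep_2(1 + M)$.
Since $G \leq |\sum_J h_J| + C\sum_J\Gamma_J$ and $\nms{\sum_J\Gamma_J}_3 \lsm 1$, we obtain \eqref{sqgain}.

Let $\Delta_J$ be the Fourier multiplier with symbol $\chi_J(\xi_1)$, so that $\Delta_J T_J u = T_J u$. Fix $z \in Z$ and consider the $J$ whose nearest point of $Z$ is $z$.
There are $O(1)$ of them of each dyadic length, and $20J \subset \{|\xi_1 - z| \sim |J|\}$. Apply the Littlewood--Paley inequality in $x_1$ to each of these $O(1/\vep_1)$ families.
This shows that $(\Phi_J) \mapsto \sum_J\Delta_J\Phi_J$ maps $L^p(l^2)$ to $L^p$ with norm $O(1/\vep_1)$ for $p = 5$ and $p = 7$.
We use $p = 5$ for $(1_{\{G > \alpha^2\}}T_J u)_J$ and $p = 7$ for $(1_{\{G \leq \alpha^2\}}T_J u)_J$. By Chebyshev's inequality,
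\begin{align*}
|\{|F_1| > \alpha/3\}| &\lsm \vep_1^{-7}\int\min\big((G/\alpha^2)^{5/2}, (G/\alpha^2)^{7/2}\big)\\
&\lsm \vep_1^{-7}\int_0^\infty\min(s^{3/2}, s^{5/2})\,\nu(s\alpha^2)\, ds.
\end{align*}
Let $R_1(\alpha)$ be the supremum of the left hand side over $|u| \leq v$. Since $\int_0^\infty\min(s^{3/2}, s^{5/2})s^{-3}\, ds < \infty$,
\eqref{sqgain} gives $\int\alpha^5R_1\, d\alpha \lsm \vep_1^{-7}(1 + \vep_2 M)$.

Altogether, $R := R_0 + R_1 + R_2$ satisfies $\int\alpha^5R\, d\alpha \lsm \vep_1^{-7} + (\vep_1^2 + \vep_1^{-7}\vep_2)M$.
Choose $\vep_1$ small in terms of $\vep$, then $\vep_2$ small, and then $K$ large.
\end{proof}

\subsection{Local bilinear estimates}
In this subsection we fix a transverse configuration at scale $\rho$ and a grouping $\{\tau\}$.

\begin{lemma}\label{local}
Let $Q$ be a square of side length $\ell \leq 1/\rho$, and put $a_\tau := \av{|F_\tau|^2}_Q^{1/2}$. Let $\mc{S}$ be a set of $\tau$'s such that
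$|\tau| \leq 1/\ell$ for $\tau \in \mc{S}$ and $|\tau| \geq 1/\ell$ for $\tau \notin \mc{S}$. If $\sum_{\tau \in \mc{S}}a_\tau \leq c\alpha$ with $c$ a small absolute constant, then
\[
\alpha^4|E(\alpha) \cap Q| \lsm |Q|\Big(\sum_{\tau \notin \mc{S}}a_\tau^2\Big)^2.
\]
\end{lemma}
\begin{proof}
Each $\wh{F_\tau}$ is supported within $O(1/\ell)$ of the arc above $\tau$. For $\tau \in \mc{S}$, Bernstein's inequality therefore gives $\sup_Q|F_\tau| \lsm a_\tau$.
Consequently the functions $\Phi_j := \eta_Q\sum_{\tau \subset I_j,\, \tau \notin \mc{S}}F_\tau$, $j = 1, 2$, both exceed $\alpha/2$ in modulus on $E(\alpha) \cap Q$.
For $\tau \notin \mc{S}$, the Fourier supports of the $\eta_Q F_\tau$ have bounded overlap, so $\nms{\Phi_j}_2^2 \lsm |Q|\sum_{\tau \notin \mc{S}}a_\tau^2$.

The support $X_j$ of $\wh{\Phi_j}$ lies within $O(1/\ell)$ of the arc above $I_j$. The two arcs are transverse, so $|X_1 \cap (\omega - X_2)| \lsm \ell^{-2}$ for every $\omega$.
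Applying Cauchy--Schwarz to $\wh{\Phi_1} \ast \wh{\Phi_2}$ gives $\nms{\Phi_1\Phi_2}_2^2 \lsm \ell^{-2}\nms{\Phi_1}_2^2\nms{\Phi_2}_2^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{stop}
Suppose the grouping has at most $m$ intervals, and let $G := \sum_\tau|F_\tau|^2$. If $r > 0$ and $\alpha^2 \geq Cmr$ with $C$ a large absolute constant, then
\[
\alpha^4|E(\alpha)| \lsm \int(G - r)_+^2.
\]
\end{lemma}
\begin{proof}
Tile the plane by squares of side $1/\rho$ and subdivide dyadically. Select the maximal squares $Q$ with $\av{G}_Q > 2r$.
On any square with $\av{G}_Q \lsm r$, Cauchy--Schwarz gives $\sum_\tau a_\tau \lsm (mr)^{1/2}$, so that $\sum_\tau a_\tau \leq c\alpha$ if $C$ is large.

A point outside the selected squares lies in a square $Q$ of side at most $1/4$ with $\av{G}_Q \leq 2r$. Lemma \ref{local}, with every $\tau$ in $\mc{S}$, gives $|E(\alpha) \cap Q| = 0$.
So the selected squares cover $E(\alpha)$ up to a null set.

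Let $Q$ be a selected square of side $\ell$, and let $\mc{S} := \{\tau : |\tau| < 1/\ell\}$. If $\ell = 1/\rho$, then $\mc{S}$ is empty.
If $\ell < 1/\rho$, comparison with the parent of $Q$ gives $\av{G}_Q \lsm r$. In both cases Lemma \ref{local} applies, and $\alpha^4|E(\alpha) \cap Q| \lsm |Q|\av{G}_Q^2$.
Since $\av{G}_Q > 2r$, we have $\av{G}_Q \leq 2\av{(G - r)_+}_Q \lsm \inf_Q\mc{M}((G - r)_+)$. Now sum over the selected squares and use the maximal theorem in $L^2$.
\end{proof}

\subsection{Small amplitudes}
\begin{proof}[Proof of Lemma \ref{small}]
In the degenerate case, with $J \subset \sigma$, the left hand side is at most $\ld_{v'|_\sigma}(\beta)$. This is controlled by the range $1/2 \leq s \leq 1/W_\sigma$ of the term indexed by $\sigma$.

In the other case we use the notation \eqref{fdef}. The distribution function of $f_\sigma$ is at most $\ld_{v'|_\sigma}$. So by \eqref{layer} it suffices to prove
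\begin{equation}\label{smallgoal}
\beta^5|E(C\beta)| \lsm \sum_\sigma W_\sigma^{-1}\int_{\{|f_\sigma| > \beta W_\sigma\}}|f_\sigma|^5,
\end{equation}
and we may do so after rescaling. The hypothesis gives $S_\sigma \lsm \beta^2W_\sigma^2$ everywhere. If $h_\sigma$ is the high part of $|f_\sigma|^2$ formed from the $f_\ta$, then
\begin{equation}\label{lowsmall}
\big||f_\sigma|^2 - h_\sigma\big| \lsm \beta^2W_\sigma^2.
\end{equation}

For $m = 1, 2, 4, \ldots$, let $\Sigma_m$ be the set of $\sigma$ with $1/(2m) < W_\sigma \leq 1/m$, and let $N_m := \#\Sigma_m$. Then $\sum_m N_m/m \leq 2$. For nonempty $\Sigma_m$, put
\[
G_m := \sum_{\sigma \in \Sigma_m}|f_\sigma|^2, \qquad t_m := N_m\beta^2/m^2.
\]
Let $t \geq C't_m$ with $C' \geq 2$ large, and let $\mu := t/N_m$. By \eqref{lowsmall}, $\big||f_\sigma|^2 - h_\sigma\big| \leq \mu/2$ for $\sigma \in \Sigma_m$.
Lemma \ref{sector}, with every $\mu_\sigma$ equal to $\mu$, then gives
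\[
|\{G_m > Ct\}| \lsm t^{-2}\sum_{\sigma \in \Sigma_m}\int_{\{|f_\sigma|^2 > t/(2N_m)\}}|f_\sigma|^4.
\]
Integrating against $t^{3/2}\, dt$ over $t \geq C't_m$, we find an absolute $C''$ such that $H_m := (G_m - C''t_m)_+$ satisfies
\begin{equation}\label{hm}
\int H_m^{5/2} \lsm N_m^{1/2}\sum_{\sigma \in \Sigma_m}\int_{\{|f_\sigma| > \beta W_\sigma\}}|f_\sigma|^5.
\end{equation}

Fix a square $Q$ of side $1/\rho$. We apply Lemma \ref{local} to the grouping into single $\sigma$'s, for which any choice of $\mc{S}$ is allowed.
Write $A_m := \av{G_m}_Q = \sum_{\sigma \in \Sigma_m}a_\sigma^2$, and call $m$ \emph{active} if $A_m > 2C''t_m$. The inactive classes satisfy
\[
\sum_{m \text{ inactive}}\ \sum_{\sigma \in \Sigma_m}a_\sigma \leq \sum_{m \text{ inactive}}(N_mA_m)^{1/2} \lsm \beta\sum_m N_m/m \lsm \beta.
\]
If no $m$ is active, it follows that $|E(C\beta) \cap Q| = 0$. Otherwise, set
\[
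\Lambda := \max_{m \text{ active}}m^{1/2}A_m^{5/2}, \qquad m_0 := \beta^{5/2}\Lambda^{-1/2},
\]
so that $A_m \leq \Lambda^{2/5}m^{-1/5}$ for active $m$. Summing geometric series over the active $m$ gives
\[
\sum_{m \leq m_0}(N_mA_m)^{1/2} \lsm \Lambda^{1/5}m_0^{2/5} = \beta, \qquad \sum_{m > m_0}A_m \lsm \Lambda^{2/5}m_0^{-1/5} = (\Lambda/\beta)^{1/2}.
\]
Let $\mc{S}$ consist of the inactive classes and the active classes with $m \leq m_0$. For large $C$, Lemma \ref{local} yields $\beta^5|E(C\beta) \cap Q| \lsm |Q|\Lambda$.

For active $m$ we have $A_m \leq 2\av{H_m}_Q$. By H\"older's inequality,
\[
\beta^5|E(C\beta) \cap Q| \lsm \sum_m m^{1/2}\int H_m^{5/2}w_Q.
\]
Sum this over a tiling by squares $Q$ and insert \eqref{hm}. Since $(mN_m)^{1/2} \lsm m \leq W_\sigma^{-1}$ for $\sigma \in \Sigma_m$, we obtain \eqref{smallgoal}.
\end{proof}

\subsection{Large amplitudes}
\begin{proof}[Proof of Lemma \ref{large}]
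Let $k = n/2$ and $L := 2^k$, and use the notation \eqref{fdef}. We first construct a majorant that does not depend on $u$. Let
\[
\Omega_\ta(x) := \delta^3\big(1 + |(\delta(x_1 + 2c_\ta x_2), \delta^2x_2)|\big)^{-10},
\]
and define
\[
b_\ta := W_\ta^{-1}\,\Omega_\ta \ast v_\ta^2, \qquad \mc{A} := \Big(\sum_{\ta \subset J \cup J'}W_\ta b_\ta^3\Big)^{1/3}.
\]
By Young's inequality, $\int\mc{A}^3 \lsm \sum_\ta W_\ta^{-2}\nms{v_\ta}_6^6 = 1$. If $|u| \leq v$, then $|f_\ta|^2 \lsm W_\ta b_\ta$ by \eqref{kernel}.
So for any nonoverlapping intervals $\tau$, H\"older's inequality gives
\begin{equation}\label{holder}
\sum_\tau S_\tau \lsm \mc{A}, \qquad \sum_\tau S_\tau^2 \lsm \big(\max_\tau W_\tau\big)\mc{A}^2.
\end{equation}
We claim that for all $|u| \leq v$ and $\alpha > 0$,
\begin{equation}\label{largegoal}
\alpha^6|E_{J, J'}(u, \alpha)| \lsm \int_{\{\mc{A} \geq c\alpha^2/L\}}\min(\mc{A}^3, \alpha^6) + n\alpha^2X, \qquad X := \sum_{\sigma \in P_{1/L}([0, 1])}\int S_\sigma^2.
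\end{equation}

Assume this for the moment. The integral of the first term against $d\alpha/\alpha$ is $\lsm (1 + \log L)\int\mc{A}^3 \lsm n$.
For the second term, Cauchy--Schwarz gives $S_\sigma^2 \leq W_\sigma\sum_{\ta \subset \sigma}W_\ta^{-1}|f_\ta|^4$. If $|u| \leq v^{\kappa\alpha, k}$, this implies
\[
X \lsm \sum_\sigma\sum_{\ta \subset \sigma}\frac{W_\sigma}{W_\ta}\int_{\{v_\ta^2 > \kappa^2\alpha^2W_\sigma W_\ta\}}v_\ta^4.
\]
The integral of the right hand side against $\alpha\, d\alpha$ equals $\frac{1}{2}\kappa^{-2}\sum_\ta W_\ta^{-2}\nms{v_\ta}_6^6 = \frac{1}{2}\kappa^{-2}$. So the lemma follows from \eqref{largegoal}.

In the degenerate case, Lemma \ref{fc} gives $\nms{T_J u}_4^4 \lsm \int S_J^2 \leq X$, which proves \eqref{largegoal}.
Otherwise we rescale as in Section \ref{rescale}; this leaves \eqref{largegoal} unchanged. The intervals $\sigma$ now have length $\rho = 1/(Ld)$ and the $\ta$ have length $\delta' = \delta/d$.
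Since $d \leq 1$, we have $\delta' \leq \rho^2$. The rescaled $\Omega_\ta$ is given by the same formula, with $\delta'$ in place of $\delta$ and with $|c_\ta| \leq 2$. Hence
\begin{equation}\label{temper}
\mc{A}(x + y) \lsm (1 + \delta'|y|)^{10}\mc{A}(x).
\end{equation}

Tile the plane by squares $B$ of side $1/\delta'$. By \eqref{temper}, $\mc{A} \sim \mc{A}_B := \mc{A}(c_B)$ on $B$.
For $m = 1, 2, 4, \ldots, L$, put $r_m := c'\alpha^2/m$, where $c'$ is a small absolute constant chosen below.
For squares with $\mc{A}_B > r_1$, the trivial bound $\alpha^6|B|$ is controlled by the first term of \eqref{largegoal}. Sort the remaining squares into the families
\[
\mc{B}_m := \{B : r_m/2 < \mc{A}_B \leq r_m\} \quad (m < L), \qquad \mc{B}_L := \{B : \mc{A}_B \leq r_L\}.
\]

Fix $m$, let $U_m$ be the union of the squares in $\mc{B}_m$, and let $\psi := \sum_{B \in \mc{B}_m}\eta_B$. Then $\psi \geq 1$ on $U_m$. By \eqref{temper} and the decay of $\eta$,
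\begin{equation}\label{psi}
\psi \lsm 1, \qquad \psi\mc{A} \lsm r_m, \qquad \psi\mc{A}^2 \lsm r_m^2, \qquad \int\psi \lsm |U_m|.
\end{equation}
The Fourier support of $\psi$ lies in $\{|\xi| \leq \rho^2/100\}$. Therefore the functions $F_\sigma := \psi f_\sigma$ also form a transverse configuration at scale $\rho$.
This is where we use $k \leq n/2$.

If $m < L$, choose greedily a grouping into $O(m)$ intervals $\tau$, each of which is a single $\sigma$ or has $W_\tau \leq 1/m$. If $m = L$, use the grouping into single $\sigma$'s, of which there are at most $m$.
Let $H$ be the sum over $\tau$ of the high parts of $|F_\tau|^2$ at scale $\rho$. Only those $\tau$ that contain more than one $\sigma$ contribute to $H$; we denote sums over them by $\sum'$.
Let $h_\sigma$ be the high part of $|f_\sigma|^2$ at scale $\delta'$, and let $h := \sum_\sigma h_\sigma$.

Lemma \ref{fc} at both scales, together with \eqref{holder} and \eqref{psi}, gives
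\[
G := \sum_\tau|F_\tau|^2 \leq |H| + C\psi^2\sum_\sigma|f_\sigma|^2 \leq |H| + C'|h| + C'r_m,
\]
where $C'$ does not depend on $c'$. The same three results give $\nms{h}_2^2 \lsm X$ and
\begin{align*}
\nms{H}_2^2 &\lsm {\sum_\tau}'\int\psi^4\Big(\sum_{\sigma \subset \tau}|f_\sigma|^2\Big)^2
\lsm {\sum_\tau}'\int\psi^4S_\tau^2 + {\sum_\tau}'\Big\|\sum_{\sigma \subset \tau}h_\sigma\Big\|_2^2\\
&\lsm 1_{\{m < L\}}\,m^{-1}r_m^2|U_m| + X.
\end{align*}
If $c'$ is small enough, Lemma \ref{stop} applies with $r = C'r_m$. Since $\psi \geq 1$ on $U_m$, we get
\[
\alpha^6|E_{J, J'}(u, \alpha) \cap U_m| \lsm \alpha^2\big(\nms{H}_2^2 + \nms{h}_2^2\big) \lsm 1_{\{m < L\}}\,r_m^3|U_m| + \alpha^2X.
\]
For $m < L$ we have $\mc{A} \sim r_m$ on $U_m$, and $\alpha^2/L \lsm r_m \lsm \alpha^2$. The sets $U_m$ are disjoint and there are $O(n)$ of them. Summing in $m$ proves \eqref{largegoal}.
\end{proof}

\subsection{The $O((\log\frac{1}{\delta})^{1/6})$ bound}
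We first combine Lemmas \ref{bilred} and \ref{small}.

\begin{cor}\label{split}
For each $\vep > 0$ there is $K = K(\vep) \geq 1$ with the following property. If $\nms{v} = 1$, there is a function $R \geq 0$ with $\int_0^\infty\alpha^5R\, d\alpha \leq \vep M(n) + K$ such that
\begin{equation}\label{spliteq}
\ld_{v'}(\alpha) \leq \ld_{v^{\alpha/K, k}}(\alpha/2) + R(\alpha) + K\sum_{\sigma \in P_{2^{-k}}([0, 1])}W_\sigma^4\int_{1/2}^\infty s^4\ld_{v'|_\sigma}\Big(\frac{s\alpha W_\sigma}{K}\Big)\, ds
\end{equation}
for all $v' \leq v$, all $0 \leq k \leq n$, and all $\alpha > 0$. The weights are those of $v$.
\end{cor}
\begin{proof}
Let $K_0$, $\mc{Q}$, and $R_0$ be given by Lemma \ref{bilred} for $\vep/64$. Put $R(\alpha) := R_0(\alpha/2)$, and let $K$ be a large absolute multiple of $K_0$. Set $\beta := \alpha/K$.
Given $|u| \leq v'$, write $u = u' + u''$, where $u'_\ta$ is the restriction of $u_\ta$ to $\{v_\ta^2 > \beta^2W_\sigma W_\ta\}$.
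Then $|u'| \leq v^{\beta, k}$, so $|\{|Tu'| > \alpha/2\}|$ is at most the first term of \eqref{spliteq}.
To $|\{|Tu''| > \alpha/2\}|$ we apply Lemma \ref{bilred}. Since $\alpha/(2K_0) \geq C\beta$, Lemma \ref{small} bounds each of the at most $K_0$ resulting bilinear terms.
\end{proof}

Next we extend Lemma \ref{large} to finer scales. The constants here are allowed to grow rapidly with $i$.

\begin{lemma}\label{iterate}
Let $i \geq 1$ and $\kappa, \vep > 0$. There is $C = C(i, \kappa, \vep)$ such that if $n$ is a positive multiple of $2^i$ and $k = (1 - 2^{-i})n$, then every amplitude $v \neq 0$ satisfies
\begin{equation}\label{itereq}
\int_0^\infty\alpha^5\ld_{v^{\kappa\alpha, k}}(\alpha)\, d\alpha \leq \big(Cn + \vep M(n)\big)\nms{v}^6.
\end{equation}
\end{lemma}
\begin{proof}
Since $(av)^{a\beta, k} = av^{\beta, k}$ for $a > 0$, we may assume $\nms{v} = 1$. We induct on $i$, proving the statement for all $\kappa$ and $\vep$ at once.
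For $i = 1$, apply Lemma \ref{bilred} to $v$, and then apply Lemma \ref{large}, with $K\kappa$ in place of $\kappa$, to each pair in $\mc{Q}$.

Let $i \geq 2$. Take $K$ and $R$ from Corollary \ref{split} for $\vep/4$. Use \eqref{spliteq} with $v' = v^{\kappa\alpha, k}$ and with the partition $P_{2^{-n/2}}([0, 1])$, whose elements we call $\tau$.
Integrate against $\alpha^5\, d\alpha$. By the case $i = 1$ and the bound on $R$, the first two terms contribute at most $C(\vep)n + \frac{\vep}{2}M(n)$.

For the third term, note that the weights of $v|_\tau$ are those of $v$ divided by $W_\tau$. Since $k \geq n/2$, this gives
\[
v^{\beta, k}|_\tau = (v|_\tau)^{\beta W_\tau, k}.
\]
After the substitution $\alpha' = s\alpha W_\tau/K$, the third term therefore contributes
\begin{equation}\label{third}
K^7\sum_\tau W_\tau^{-2}\int_{1/2}^\infty\mc{I}_\tau(s)\,\frac{ds}{s^2}, \qquad
\mc{I}_\tau(s) := \int_0^\infty\alpha'^5\ld_{(v|_\tau)^{K\kappa\alpha'/s,\, k}}(\alpha')\, d\alpha'.
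\end{equation}
For all $s$, \eqref{mdef} gives $\mc{I}_\tau(s) \leq M(n)W_\tau^3$. We use this for $s > s_0$, where $s_0 \geq 1$ is chosen below.

For $s \leq s_0$ we have $\mc{I}_\tau(s) \leq \mc{I}_\tau(s_0)$, because lowering the threshold enlarges the large part.
Rescale $\tau$ to $[0, 1]$. This preserves the weights of $v|_\tau$ and multiplies both sides of \eqref{itereq} by the same factor. It replaces $n$ by $n/2$, and $k$ by
\[
k - \frac{n}{2} = (1 - 2^{-(i - 1)})\frac{n}{2}.
\]
By the induction hypothesis and $M(n/2) \leq M(n)$, for any $\vep' > 0$ we have $\mc{I}_\tau(s_0) \leq (C'n + \vep'M(n))W_\tau^3$, where $C' = C(i - 1, K\kappa/s_0, \vep')$.

Since $\sum_\tau W_\tau = 1$, the quantity \eqref{third} is at most
\[
K^7\big(2C'n + 2\vep'M(n) + s_0^{-1}M(n)\big).
\]
Choose $s_0$ and $\vep'$ so that $K^7(2\vep' + s_0^{-1}) \leq \vep/2$. This closes the induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rec}]
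Let $K = K(1/4)$ be the constant in Corollary \ref{split}. It does not depend on $i$. Let $\nms{v} = 1$. Apply \eqref{spliteq} with $v' = v$ and $k = (1 - 2^{-i})n$, and integrate against $\alpha^5\, d\alpha$.

By Lemma \ref{iterate} with $\kappa = 2/K$ and $\vep = 2^{-8}$, the first term contributes at most $C(i)n + \frac{1}{4}M(n)$. The second contributes at most $K + \frac{1}{4}M(n)$.
By Lemma \ref{parab}, the third contributes at most
\[
K\sum_\sigma W_\sigma^4\int_{1/2}^\infty s^4\Big(\frac{K}{sW_\sigma}\Big)^6M(2^{-i}n)W_\sigma^3\, ds = 2K^7M(2^{-i}n).
\]
Take the supremum over $v$. Since $M(n)$ is finite, we can absorb $\frac{1}{2}M(n)$ into the left hand side. This proves the lemma with $C_0 = 4K^7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Fix $i$ with $2^i \geq 2C_0$, and let $n_j := 2^{ij}$. Lemma \ref{rec} gives
\[
\frac{M(n_j)}{n_j} \leq C_i + \frac{1}{2}\cdot\frac{M(n_{j - 1})}{n_{j - 1}} \qquad (j \geq 1).
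\]
So $M(n_j) \lsm n_j$, and monotonicity gives $M(n) \lsm n + 1$ for all $n$. Taking $v = |u|$ in \eqref{mdef}, we conclude that
\begin{equation}\label{tbound}
\nms{Tu}_6 \lsm (n + 1)^{1/6}\Big(\sum_\ta\nms{u_\ta}_6^2\Big)^{1/2}
\end{equation}
for $u_\ta \in L^2 \cap L^\infty$. By density, this holds for all $u_\ta \in L^6$.

Now let $\delta^{-1} \in \N$ be arbitrary, and choose $n$ with $\delta \leq 2^{-n} < 2\delta$. For each half-open dyadic interval $\ta$ of length $2^{-n}$, let $u_\ta$ be the sum of the $f_J$ with $c_J \in \ta$.
There are at most two such $J$, and each has $\mc{N}_2(J) \subset \mc{N}_3(\ta)$. Hence $Tu = \sum_J f_J$, and \eqref{tbound} proves the theorem.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
If $B$ has side length $\delta^{-2}$, then $f_J := \eta_B\E_J g$ has Fourier support in $\mc{N}_2(J)$. Apply Theorem \ref{global} and use $1_B \leq \eta_B^6 \lsm w_B$.
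\end{proof}

\begin{rem}
Our argument controls only the integral in \eqref{mdef}. It does not decide whether the weak-type bound $\nms{\sum_J f_J}_{L^{6, \infty}} \lsm (\sum_J\nms{f_J}_6^2)^{1/2}$ holds with no loss.
\end{rem}

\section{The lower bound}\label{lower}
We include the standard deduction for completeness. It is known that
\begin{equation}\label{vmv}
\int_{[0, 1]^2}\Big|\sum_{j = 0}^{N - 1}e(jx + j^2t)\Big|^6\, dx\, dt \gtrsim N^3\log 2N
\end{equation}
for all $N \geq 1$; see \cite[p.~118]{bourgain}, and \cite{bb} for an asymptotic formula.

Let $\delta = 1/N$ and $B = [0, N^2]^2$. For $0 < \vep < \delta$, let $g := \vep^{-1}\sum_{j = 0}^{N - 1}1_{[j/N,\, j/N + \vep]}$.
Then $|\E_J g| \leq 1$, so $\nms{\E_J g}_{L^6(w_B)}^6 \leq |B|$ for each $J \in P_\delta([0, 1])$.
As $\vep \to 0$, the function $\E_{[0, 1]}g$ converges uniformly on $B$ to $\sum_j e(jx_1/N + j^2x_2/N^2)$.
By periodicity, the left hand side of \eqref{vmv} is therefore at most $D(\delta)^6N^3$. Hence $D(\delta) \gtrsim (\log\frac{2}{\delta})^{1/6}$, and Theorem \ref{main} is proved.

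\end{document}
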